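\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{problem}[lemma]{Problem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}

\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\oB}{\overline{B}}

\title{Dunkl's intertwining operator and random walks on reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an explicit positive formula for Dunkl's intertwining operator for every finite real or complex reflection group and every nonnegative multiplicity. The operator averages a function over one random matrix, the discounted time average of a random walk on the group. As a consequence, for every $\beta>0$ the Harish-Chandra--Itzykson--Zuber function is the Laplace transform of a random doubly stochastic matrix, and it is a nonincreasing function of $\beta$.
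\end{abstract}

\maketitle

\section{Introduction}

Let $W$ be a finite reflection group acting on a real or complex vector space $\fh$. Let $k$ be a nonnegative, conjugation invariant function on the set $S$ of its reflections. The Dunkl operators $T_\xi$ (\cite{D89,DO}) are commuting deformations of the directional derivatives $\partial_\xi$. The {\em intertwining operator} $V_k$ is the unique degree preserving operator on polynomials such that $V_k1=1$ and $T_\xi V_k=V_k\partial_\xi$. It sends the exponential function to the Dunkl kernel $E_k(x,y)$, whose average over $W$ is the multivariate Bessel function $J_k(x,y)$. For $W=\{\pm1\}$ and $k>0$ one has
\begin{equation}\label{rank one}
V_kf(x)=\mathrm{const}\cdot\int_{-1}^1f(bx)\,(1-b)^{k-1}(1+b)^k\,db.
\end{equation}

For real groups, Dunkl \cite{D91} conjectured that $V_k$ is a positive operator, and R\"osler \cite{R} proved it: for each $x$ there is a probability measure $\mu_x$ on the convex hull of $Wx$ with $V_kf(x)=\int f\,d\mu_x$. A second proof was given in \cite{RV1}. Both proofs obtain $\mu_x$ indirectly, one point $x$ at a time. Explicit formulas have been found for $S_3$ \cite{D95}, for $B_2$ with equal multiplicities \cite{D07}, and for dihedral groups \cite{DBL}. For symmetric groups there are recursions in the rank \cite{GK,Sa} and a formula for functions of one coordinate \cite{Xu}. An explicit formula for an arbitrary group is a long-standing open problem (see \cite{DBL,Xu}). We consider it in the following strong form, modelled on \eqref{rank one}.

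\begin{problem}\label{pr:Dunkl}
Find a probability measure $\nu_k$ on $\End(\fh)$, independent of $x$, such that
$$
V_kf(x)=\int f(Bx)\,d\nu_k(B).
$$
\end{problem}

For the symmetric group this is related to a question about random matrices. Let $W=S_N$ and $k=\beta/2$. If $\beta=1,2,4$ and $U$ is Haar distributed on the orthogonal, unitary or compact symplectic group respectively, then $J_{\beta/2}$ is the Harish-Chandra--Itzykson--Zuber integral (see \cite{BF,Fo}):
\begin{equation}\label{HCIZ}
J_{\beta/2}(x,y)=\BE\exp\Big(\sum_{i,j}y_i\,|U_{ij}|^2\,x_j\Big).
\end{equation}
Edelman \cite{Ed} proposed that Haar matrices should have ``ghost'' versions for all $\beta>0$. Only the doubly stochastic matrix $(|U_{ij}|^2)$ enters \eqref{HCIZ}, so this part of the proposal has a precise meaning.

\begin{problem}\label{pr:ghost}
For each $\beta>0$, is there a random doubly stochastic matrix which can replace $(|U_{ij}|^2)$ in \eqref{HCIZ} for all $x$ and $y$?
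\end{problem}

In this article we solve both problems. Put $\gamma=\sum_{s\in S}k_s$ and assume that $\gamma>0$, since otherwise $V_k$ is the identity. Let $s_1,s_2,\ldots$ and $v_1,v_2,\ldots$ be independent random variables, where $s_j$ equals $s\in S$ with probability $k_s/\gamma$ and $v_j$ has density $\gamma v^{\gamma-1}$ on $(0,1)$. Define
\begin{equation}\label{def B}
B_k=(1-v_1)\,1+v_1(1-v_2)\,s_1+v_1v_2(1-v_3)\,s_2s_1+\cdots.
\end{equation}
This is a random element of the convex hull $\conv(W)\subset\End(\fh)$.

\begin{theorem}\label{thm:main}
For every finite real or complex reflection group and every polynomial $f$ one has
$$
V_kf(x)=\BE\,f(B_kx).
$$
In particular, $E_k(x,y)=\BE\,e^{y(B_kx)}$ for every linear function $y$.
\end{theorem}

The proof does not use R\"osler's theorem, and it extends that theorem to complex groups. For real groups it shows that $\mu_x$ is the law of $B_kx$. Linearity in $x$ gives information which the existence of the individual measures does not.

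\begin{corollary}\label{cor:convex}
Let $\fh$ be real, and extend $V_k$ to continuous functions by $V_kf(x)=\int f\,d\mu_x$. Then $V_k$ sends convex functions to convex functions. It does not increase the Lipschitz constant with respect to any $W$-invariant norm.
\end{corollary}

We can also describe the null sets of these measures. Let $W_k$ be the subgroup generated by the reflections with $k_s>0$. By Lebesgue measure on a polytope we mean the restriction of Lebesgue measure on its real affine hull.

\begin{theorem}\label{thm:support}
The law of $B_k$ is equivalent to Lebesgue measure on $\conv(W_k)$. For every $x\in\fh$, the law of $B_kx$ is equivalent to Lebesgue measure on $\conv(W_kx)$.
\end{theorem}

Next we compare different multiplicities. R\"osler and Voit \cite{RV2} showed that $V_{k'}V_k^{-1}$ need not be positive for $k'\ge k$, and that $J_{k'}$ need not be an average of the functions $J_k$. Along rays in the space of multiplicities a weaker comparison always holds. Let $\oB_k=B_kg$, where $g\in W$ is uniform and independent of $B_k$.

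\begin{theorem}\label{thm:monotone}
If $\Phi$ is a convex function on $\End(\fh)$, then $a\mapsto\BE\,\Phi(\oB_{ak})$ is nonincreasing on $(0,\infty)$. In particular, if $\fh$, $x$ and $y$ are real, then $J_{ak}(x,y)$ is nonincreasing in $a$.
\end{theorem}

\begin{corollary}\label{cor:ghost}
Let $W=S_N$ with $N\ge2$, let $\beta>0$, and put $Q=\oB_{\beta/2}$. Then $Q$ is doubly stochastic, and
$$
J_{\beta/2}(x,y)=\BE\exp\Big(\sum_{i,j}y_i\,Q_{ij}\,x_j\Big)\qquad\text{for all }x,y.
$$
The law of $Q$ is invariant under transposition and under permutations of rows and of columns. Each row and each column has the Dirichlet distribution with parameters $(\beta/2,\ldots,\beta/2)$. For real $x,y$ the function $J_{\beta/2}(x,y)$ is nonincreasing in $\beta$.
\end{corollary}

The analytic input in our proof is the Euler identity for Dunkl operators, which is well known. Dunkl \cite{D90} used it to construct $V_k$, and the transition matrix of our random walk already appears in his construction. Maslouhi and Youssfi \cite{MY} iterated the identity to write $V_k$ as a product of resolvents. R\"osler and de Jeu \cite{RdJ} studied the corresponding differential equation along rays. The step which is new, to our knowledge, is to recognize the resulting recursion as the recursion for the moments of a single random matrix.

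Series of the form \eqref{def B} go back to Sethuraman's construction of the Dirichlet process \cite{Se}, and their Markov chain versions were studied by Dietz, Lippitt and Sethuraman \cite{DLS}. The proof of Theorem \ref{thm:monotone} uses two standard devices: the self-decomposability of the exponential distribution, and Jensen's inequality for time averages (see \cite{HPRY}). Absolute continuity and the support of a single measure $\mu_x$ were investigated in \cite{RdJ,GR}. We claim no priority for the second sentence of Theorem \ref{thm:support} in the real case.

\section{Definitions and notations}

We fix a $W$-invariant inner product on $\fh$. A reflection is an element of $W$ whose fixed space is a hyperplane. For $s\in S$, let $\alpha_s$ be a nonzero linear function vanishing on that hyperplane. Let $\CP_n$ be the space of complex valued homogeneous polynomials of degree $n$ on $\fh$. If $\fh$ is complex, then polynomials and linear functions are understood to be holomorphic.

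\subsection{Dunkl operators}

\begin{definition}
For $\xi\in\fh$ the {\em Dunkl operator} $T_\xi:\CP_n\to\CP_{n-1}$ is given by
$$
T_\xi f(x)=\partial_\xi f(x)+\sum_{s\in S}k_s\,\alpha_s(\xi)\,\frac{f(x)-f(sx)}{\alpha_s(x)}.
$$
\end{definition}

For any conjugation invariant $k$ these operators commute with each other. This was proved in \cite{D89} for real groups and in \cite{DO} for complex groups. It is the only fact about Dunkl operators that we need for Theorem \ref{thm:main}.

\begin{remark}
In \cite{DO} the operators are written in terms of the nontrivial idempotents of the cyclic group fixing a hyperplane. These idempotents have the same span as the elements $1-s$ for $s$ in that cyclic group. So the two definitions differ by a linear change of parameters. Nonnegativity of $k$ always refers to the parameters used here.
\end{remark}

Define an operator $L_n$ on $\CP_n$ by
$$
L_nf(x)=(n+\gamma)f(x)-\sum_{s\in S}k_sf(sx).
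$$

\begin{lemma}\label{lem:Euler}
Let $e_i$ be a basis of $\fh$, with coordinates $x_i$. Then $\sum_ix_iT_{e_i}f=L_nf$ for all $f\in\CP_n$. For $n\ge1$ the operator $L_n$ is injective.
\end{lemma}

\begin{proof}
The first claim follows from $\sum_ix_i\partial_{e_i}f=nf$ and $\sum_ix_i\alpha_s(e_i)=\alpha_s(x)$. Suppose that $L_nf=0$, and let $x$ maximize $|f|$ on the unit sphere. The points $sx$ also lie on the sphere, so $(n+\gamma)|f(x)|\le\gamma|f(x)|$. Hence $f=0$.
\end{proof}

\subsection{The intertwining operator}

The next statement is standard (\cite{D90,DO}). We include a proof that covers our range of parameters.

\begin{proposition}
There is a unique linear operator $V_k$ preserving each $\CP_n$ such that $V_k1=1$ and $T_\xi V_k=V_k\partial_\xi$ for all $\xi$.
\end{proposition}

\begin{proof}
To $f\in\CP_n$ associate the multilinear form $(\xi_1,\ldots,\xi_n)\mapsto T_{\xi_1}\cdots T_{\xi_n}f$. It is symmetric because the Dunkl operators commute. If it vanishes and $n\ge1$, then by induction $T_\xi f=0$ for all $\xi$, and $f=0$ by Lemma \ref{lem:Euler}. Comparing dimensions, we get an isomorphism from $\CP_n$ to the space of symmetric $n$-linear forms.

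The required properties force the form associated to $V_kf$ to be $\partial_{\xi_1}\cdots\partial_{\xi_n}f$. Take this as the definition of $V_kf$. Then $T_\xi V_kf$ and $V_k\partial_\xi f$ have the same associated form, so they are equal.
\end{proof}

\begin{definition}
For a complex valued linear function $y$ on $\fh$, the {\em Dunkl kernel} and the {\em Bessel function} are
$$
E_k(x,y)=\sum_{n\ge0}\frac{V_k(y^n)(x)}{n!},\qquad J_k(x,y)=\frac1{|W|}\sum_{g\in W}E_k(gx,y).
$$
\end{definition}

Convergence of the series will follow from Theorem \ref{thm:main}.

\subsection{The random walk}

Let $s_j$ and $v_j$ be as in \eqref{def B}. Put $u_0=1$ and $g_0=1$, and for $j\ge1$ put
$$
u_j=v_1\cdots v_j,\qquad g_j=s_j\cdots s_1.
$$
The sequence $u_j$ decreases and $\BE u_j=(\gamma/(\gamma+1))^j$, so $u_j\to0$ almost surely. Therefore
$$
B_k=\sum_{j\ge0}(u_j-u_{j+1})\,g_j
$$
is a convex combination of elements of $W_k$.

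The variables $-\log v_j$ are exponential with rate $\gamma$. Hence the times $t_j=-\log u_j$, $j\ge1$, form a Poisson process. Put $t_0=0$ and $w_t=g_j$ for $t_j\le t<t_{j+1}$. Then $w_t$ is the continuous time random walk on $W$ which starts at $1$ and jumps from $w$ to $sw$ at rate $k_s$, and
\begin{equation}\label{B as integral}
B_k=\int_0^\infty e^{-t}\,w_t\,dt.
\end{equation}

\begin{lemma}\label{lem:symmetry}
For $h\in W$, the matrix $hB_kh^{-1}$ has the same law as $B_k$. If $\fh$ is real, then so does the transpose $B_k^{\mathsf T}$.
\end{lemma}

\begin{proof}
The first claim holds because $k$ is conjugation invariant. In the real case $g_j^{\mathsf T}=s_1\cdots s_j$. This Markov chain jumps from $g$ to $gs=(gsg^{-1})g$ with probability $k_s/\gamma$. By conjugation invariance it has the same transition probabilities as the chain $g_j$. Both chains start at $1$ and are independent of the variables $v_j$.
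\end{proof}

\section{Main construction}

Fix a linear function $y$. We will compare two sequences of homogeneous polynomials,
$$
F_n(x)=\frac{V_k(y^n)(x)}{n!}\qquad\text{and}\qquad G_n(x)=\frac{\BE\,y(B_kx)^n}{n!}.
$$
Both lie in $\CP_n$, and $F_0=G_0=1$.

\begin{lemma}\label{lem:F}
For $n\ge1$ one has $L_nF_n=y\,F_{n-1}$.
\end{lemma}

\begin{proof}
The intertwining property gives $T_\xi F_n=y(\xi)F_{n-1}$. Now apply Lemma \ref{lem:Euler}.
\end{proof}

\begin{lemma}\label{lem:G}
For $n\ge1$ one has $L_nG_n=y\,G_{n-1}$.
\end{lemma}

\begin{proof}
Separating the first term of \eqref{def B}, we get
$$
B_k=(1-v_1)\,1+v_1\,B'\,s_1,
$$
where $B'$ is built in the same way from $s_2,s_3,\ldots$ and $v_2,v_3,\ldots$. Thus $B'$ has the same law as $B_k$ and is independent of $(s_1,v_1)$. Expand
$$
y(B_kx)^n=\big((1-v_1)\,y(x)+v_1\,y(B's_1x)\big)^n
$$
by the binomial theorem and take expectations. With $H_j(x)=\sum_sk_sG_j(sx)$, this gives
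$$
G_n(x)=\sum_{j=0}^ny(x)^{n-j}H_j(x)\int_0^1v^{\gamma+j-1}\,\frac{(1-v)^{n-j}}{(n-j)!}\,dv.
$$
Evaluating the beta integral, we obtain for all $n\ge0$
\begin{equation}\label{Gn}
G_n=\sum_{j=0}^n\frac{y^{n-j}H_j}{(\gamma+j)(\gamma+j+1)\cdots(\gamma+n)}.
\end{equation}
Multiply \eqref{Gn} by $\gamma+n$. The term with $j=n$ becomes $H_n$. By \eqref{Gn} for $n-1$, the other terms add up to $y\,G_{n-1}$. Hence $(\gamma+n)G_n-H_n=y\,G_{n-1}$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The operator $L_n$ is injective for $n\ge1$. So Lemmas \ref{lem:F} and \ref{lem:G} give $F_n=G_n$ by induction on $n$. This proves the theorem for $f=y^n$, and such powers span $\CP_n$. Since $B_k$ is bounded, we may sum over $n$ under the expectation, which gives the formula for $E_k$.
\end{proof}

\begin{remark}
The formula can be written without probability. Up to the factor $\gamma^r$, the joint density of $(u_1,\ldots,u_r)$ is $u_r^\gamma/(u_1\cdots u_r)$. Therefore $V_kf(x)$ is the limit, as $r\to\infty$, of
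$$
\sum_{s_1,\ldots,s_r\in S}k_{s_1}\cdots k_{s_r}\int_{1>u_1>\cdots>u_r>0}
f\Big(\sum_{j=0}^{r-1}(u_j-u_{j+1})\,g_jx+u_r\,g_rx\Big)\,u_r^\gamma\,\frac{du_1\cdots du_r}{u_1\cdots u_r}.
$$
The argument of $f$ is within $2u_r|x|$ of $B_kx$. So the error is at most $2|x|(\gamma/(\gamma+1))^r$ times the Lipschitz constant of $f$ on the ball of radius $|x|$.
\end{remark}

\begin{example}
Let $W$ be the group of $m$-th roots of unity acting on $\mathbb C$, with $k_s=k$ for all $s\ne1$. The walk $w_t$ can be described as being replaced by a uniform element of $W$ at rate $mk$. By \cite{Se}, the total coefficients of $1,\zeta,\ldots,\zeta^{m-1}$ in \eqref{B as integral} have the Dirichlet distribution with parameters $(k+1,k,\ldots,k)$. Here $\zeta=e^{2\pi i/m}$. For $m=2$ this is \eqref{rank one}.
\end{example}

\begin{proof}[Proof of Corollary \ref{cor:convex}]
A compactly supported measure on a real vector space is determined by the integrals of polynomials. Hence $\mu_x$ is the law of $B_kx$, and $V_kf(x)=\BE f(B_kx)$ for all continuous $f$. If $f$ is convex, then each function $x\mapsto f(Bx)$ is convex, and so is their average. For a $W$-invariant norm and $B\in\conv(W)$ one has $\|Bx-Bx'\|\le\|x-x'\|$. This gives the second claim.
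\end{proof}

For Theorem \ref{thm:support} we need an elementary fact.

\begin{lemma}\label{lem:affine}
Suppose that an affine map sends a polytope $P$ onto a polytope $P'$. Then it sends any finite measure equivalent to Lebesgue measure on $P$ to a measure equivalent to Lebesgue measure on $P'$.
\end{lemma}

\begin{proof}
By Fubini's theorem, the image of Lebesgue measure has a density proportional to the volume of the fiber. The relative interior of $P$ maps onto the relative interior of $P'$, so this density is positive there. Equivalent measures have equivalent images.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:support}]
The chain $g_j$ is irreducible on the finite group $W_k$. So almost surely there is a smallest $r$ with $\{g_0,\ldots,g_r\}=W_k$. Condition on the whole sequence $(s_j)$, which determines $r$, and then on $v_{r+2},v_{r+3},\ldots$. Write
$$
B_k=\sum_{j=0}^r(u_j-u_{j+1})\,g_j+u_{r+1}C,\qquad C=\sum_{j>r}\frac{u_j-u_{j+1}}{u_{r+1}}\,g_j.
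$$
The matrix $C$ lies in $\conv(W_k)$ and is determined by the conditioning.

The vector $(u_1,\ldots,u_{r+1})$ has a positive conditional density on the interior of the simplex $1\ge u_1\ge\cdots\ge u_{r+1}\ge0$. The matrix $B_k$ is an affine function of this vector. At the vertices of the simplex it takes the values $g_0,\ldots,g_r,C$, so the image of the simplex is $\conv(W_k)$.

By Lemma \ref{lem:affine}, the conditional law of $B_k$ is equivalent to Lebesgue measure on $\conv(W_k)$. The same is then true of its unconditional law. For the second claim, apply Lemma \ref{lem:affine} to the map $B\mapsto Bx$.
\end{proof}

It remains to vary the multiplicity. Let $w_t$ be the walk for $k$, let $g\in W$ be uniform and independent of it, and put $z_t=w_tg$. For $a>0$ and $r\ge0$ define
$$
M_a(r)=\int_0^\infty a^{-1}e^{-t/a}\,z_{r+t}\,dt.
$$

\begin{lemma}\label{lem:M}
For every $r\ge0$, the matrix $M_a(r)$ has the same law as $\oB_{ak}$. For $0<a<b$ one has
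\begin{equation}\label{mixture}
M_b(0)=\frac ab\,M_a(0)+\Big(1-\frac ab\Big)\int_0^\infty b^{-1}e^{-r/b}\,M_a(r)\,dr.
\end{equation}
\end{lemma}

\begin{proof}
The uniform distribution is stationary for the walk, so the law of $M_a(r)$ does not depend on $r$. The process $t\mapsto w_{at}$ is the walk for the multiplicity $ak$. Together with \eqref{B as integral}, this gives the first claim.

The coefficient of $z_t$ on the right hand side of \eqref{mixture} equals
$$
\frac{e^{-t/a}}b+\frac{b-a}b\int_0^t\frac{e^{-r/b}\,e^{-(t-r)/a}}{ab}\,dr
=\frac{e^{-t/a}}b+\frac{e^{-t/b}-e^{-t/a}}b=\frac{e^{-t/b}}b.
$$
This is its coefficient on the left hand side.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:monotone}]
Let $a<b$. Equation \eqref{mixture} expresses $M_b(0)$ as an average of the matrices $M_a(r)$ with respect to a nonrandom probability measure. By Jensen's inequality,
$$
\Phi(M_b(0))\le\frac ab\,\Phi(M_a(0))+\Big(1-\frac ab\Big)\int_0^\infty b^{-1}e^{-r/b}\,\Phi(M_a(r))\,dr.
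$$
Taking expectations and using Lemma \ref{lem:M}, we get $\BE\Phi(\oB_{bk})\le\BE\Phi(\oB_{ak})$.

By Theorem \ref{thm:main},
\begin{equation}\label{Bessel}
J_k(x,y)=\BE\,e^{y(\oB_kx)}.
\end{equation}
For real $x$ and $y$ the function $\Phi(B)=e^{y(Bx)}$ is convex, and the second claim follows.
\end{proof}

\section{Example: $W=S_N$}

Let $S_N$ act on $\BR^N$ by permutation matrices, and identify $y\in\BR^N$ with the function $x\mapsto\sum_iy_ix_i$. Put $k=\theta=\beta/2$. Then $z_t$ is the stationary random transposition walk, in which each of the $\binom N2$ transpositions is applied at rate $\theta$. The entries of $Q=\oB_\theta$ are the discounted occupation times
$$
Q_{ij}=\int_0^\infty e^{-t}\,\mathbf 1\{z_t(j)=i\}\,dt.
$$

\begin{proof}[Proof of Corollary \ref{cor:ghost}]
A convex combination of permutation matrices is doubly stochastic. The formula for $J_{\beta/2}$ is \eqref{Bessel}, and monotonicity in $\beta$ is a special case of Theorem \ref{thm:monotone}.

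The law of $Q=B_\theta g$ is invariant under right multiplication by $S_N$, since $g$ is uniform. For $h\in S_N$ one has $hQ=(hB_\theta h^{-1})(hg)$, which has the law of $Q$ by Lemma \ref{lem:symmetry}. By the same lemma, $Q^{\mathsf T}=(g^{-1}B_\theta^{\mathsf T}g)\,g^{-1}$ has the law of $Q$.

For fixed $j$, the position $z_t(j)$ starts uniformly and jumps to each other point at rate $\theta$. Equivalently, it is replaced by an independent uniform point at rate $N\theta$. So the $j$-th column of $Q$ has the law of
$$
(1-v_1)\,e_{i_0}+v_1(1-v_2)\,e_{i_1}+v_1v_2(1-v_3)\,e_{i_2}+\cdots,
$$
where all variables are independent, each $i_l$ is uniform, and each $v_l$ has density $N\theta\,v^{N\theta-1}$. By Sethuraman's theorem \cite{Se}, this vector has the Dirichlet distribution with parameters $(\theta,\ldots,\theta)$. The claim for rows follows by transposition.
\end{proof}

As a check, we compute a mixed moment. Given $z_{t'}(1)=1$, the position $z_{t'}(2)$ is uniform among the other $N-1$ points. Hence for $t\ge t'$ the probability that $z_{t'}(1)=1$ and $z_t(2)=2$ equals
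$$
\frac1N\left(\frac1N+e^{-N\theta|t-t'|}\Big(\frac1{N-1}-\frac1N\Big)\right).
$$
By symmetry the same formula holds for $t<t'$. Under the measure $e^{-t-t'}dt\,dt'$, the variable $|t-t'|$ is exponential with rate $1$. Therefore
$$
\BE\,Q_{11}Q_{22}=\frac1{N^2}\left(1+\frac1{(N-1)(N\theta+1)}\right).
$$
For $\beta=1$ and $\beta=2$ this gives
$$
\frac{N+1}{N(N-1)(N+2)}\qquad\text{and}\qquad\frac1{N^2-1}.
$$
These are the values of $\BE\,|U_{11}|^2|U_{22}|^2$ for the orthogonal and unitary groups.

\begin{remark}
For $\beta=1,2,4$, comparing Laplace transforms with \eqref{HCIZ} shows that $Qx$ has the same law as the diagonal of $U\diag(x)U^*$, for every $x$. However, the matrices $Q$ and $(|U_{ij}|^2)$ have different laws when $N\ge3$. By Theorem \ref{thm:support}, the support of $Q$ is the whole Birkhoff polytope. In particular it contains $(1+c)/2$, where $c$ is a $3$-cycle. This matrix has two rows whose supports meet in exactly one position, so it lies outside the compact set of matrices $(|U_{ij}|^2)$. Thus the measure in Problem \ref{pr:ghost} is not unique, and we do not construct a ghost version of $U$ itself.
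\end{remark}

\end{document}
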